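\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\Nb}{\mathcal N}

\title{Infinite trajectories in the mirror model with many lanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Replace each edge of $\Z^d$ by $M$ parallel lanes, and pair the lanes that meet at each vertex uniformly at random. A ray of light follows the pairings until it returns to its starting point, if it ever does. Mirror models are expected to have infinite rays in dimension three and higher when the disorder is weak. We prove this for every $d\geq3$ and every sufficiently large, fixed $M$. The proof regards each mirror as a shuffled deck of cards. After a suitable conditioning, a box of decks behaves as one larger shuffled deck whose composition is concentrated, and this step can be repeated at all scales. The case of a single lane with sparse mirrors is not covered.
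\end{abstract}
\maketitle

\section{Introduction}

\subsection{A hall of mirrors, reshuffled.}
In 1905 Lorentz described an electron in a metal as a particle bouncing among fixed, randomly placed obstacles. Ruijgrok and Cohen~\cite{RC} gave the picture a lattice form: put random mirrors on the vertices of a grid, switch on a lamp, and ask whether the light gets out. Once the mirrors are in place the motion is deterministic and reversible, so a ray either closes up or travels forever. The expected answer is that all rays close up in the plane, while some escape in higher dimension if the disorder is weak. The difficulty is that a ray is not a random walk. A mirror remembers what it did at earlier visits.

This kind of memory is familiar from card guessing. Suppose that each edge of $\Z^d$ carries $M$ lanes. A vertex is then a deck with $2d$ types of cards, the directions, and $M$ cards of each type. The ray draws from it without replacement, and we see each card that is drawn. For a single deck, Ottolini and Tripathi~\cite{OT} deal with the dependence in two steps. They condition on certain counts, given which the remaining choices are uniform and independent. They then show that the counts are concentrated. We take two similar steps on a lattice of decks, once at every scale.

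\subsection{Model and main result}
Replace each edge of $\Z^d$ by $M$ parallel edges, numbered $1,\dots,M$ and called \emph{lanes}. An end of a lane is a \emph{port}, so each vertex has $2dM$ ports. A \emph{mirror} at a vertex is a perfect matching of its ports. A ray that arrives at a port leaves through the port matched to it. Once every vertex has a mirror, the lanes are partitioned into \emph{trajectories}, each closed or doubly infinite.

\begin{theorem}\label{thm:main}
For every $d\geq3$ there is $M_0(d)$ with the following property. If $M\geq M_0(d)$ and the mirrors are independent and uniform, then a given lane lies on an infinite trajectory with probability at least $1-M^{-1/(400d)}$.
\end{theorem}

By ergodicity, a positive density of the lanes then lies on infinite trajectories almost surely. The proof also tolerates a small density of other vertices, such as empty ones where every ray goes straight. Call a law on mirrors \emph{isotropic} if it is invariant under the symmetries of $\Z^d$ that fix the vertex, and under renumbering the lanes of all edges by one permutation.

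\begin{theorem}\label{thm:general}
The conclusion of Theorem~\ref{thm:main} holds for independent mirrors with law $(1-\varepsilon)\lambda_0+\varepsilon\lambda_1$, where $\lambda_0$ is uniform, $\lambda_1$ is isotropic and $\varepsilon\leq M^{-1/20}$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} is the case $\varepsilon=0$. The disorder can be made weak by having many lanes or by having few mirrors. We settle the existence of infinite trajectories in the first regime, in all dimensions where it is expected. We do not prove the conjecture for the second regime, in which $M=1$ and most vertices are empty.
\end{remark}

\subsection{Related literature}
In the plane, with one lane and a diagonal mirror of fair random orientation at every vertex, all trajectories are closed. This follows from a comparison with critical percolation; see~\cite{BT,Gr}. Kozma and Sidoravicius~\cite{KS} showed that at any density the planar ray reaches distance $n$ with probability at least $1/(2n+1)$. If some vertices scatter the ray afresh at each visit, the ray is a Markov chain in a random environment, and escape was studied in~\cite{GMV}.

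The closest result we know is due to Elboim, Gloria and Hern\'andez~\cite{EGH}, who also record the conjecture for $d\geq3$. They prove that for $d\geq4$ and a small density $p$ of mirrors, the ray is diffusive up to times given by any fixed power of $1/p$. Similar loop models describe quantum networks with spin symmetry~\cite{Ca}, and an extended phase is observed numerically in three dimensions~\cite{OSC}. For the interchange process, a related model of random permutations, Elboim and Sly~\cite{ES} proved that there are infinite cycles when $d\geq5$. We know of no earlier proof that a nondegenerate mirror model on $\Z^d$ with independent isotropic mirrors has infinite trajectories.

The scheme of conditioning and then removing the conditioning also appears in~\cite{OT}, although none of the theorems there is used; see~\cite{DM} for later work on that game. Induction on scales with isolated bad boxes, isotropy and a resolvent expansion comes from the theory of random walks in random environments~\cite{BK,BZ}. Building a large permutation from a few layers of smaller ones goes back to Clos~\cite{Cl}, and H\aa stad~\cite{Ha} analyzed a random version. Lemma~\ref{lem:shuffle} is a variant with uneven wiring, whose last step is a path coupling~\cite{BD}.

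\section{Proofs}
Fix $d\geq3$. Constants $c,C$ depend only on $d$. We write $|\cdot|$ for the supremum norm on $\Z^d$, $\|\cdot\|$ for the $\ell^1$ norm, and $d_{tv}$ for total variation distance. We use two standard inequalities.
\begin{itemize}
\item (Freedman~\cite{Fr}.) A martingale started at $0$, with increments bounded by $b$ and total conditional variance at most $V$, leaves $[-t,t]$ with probability at most $2\exp(-t^2/(2V+2bt))$.
\item (McDiarmid~\cite{Mc}.) If changing one of $m$ independent variables changes $f$ by at most $b$, then $\PP(|f-\E f|>t)\leq2\exp(-2t^2/(mb^2))$.
\end{itemize}

\subsection{Main idea}
We describe the trajectories at a sequence of \emph{levels}, using some auxiliary independent random variables called \emph{labels}. Each level has an odd integer $R$, a real number $D$, and the following objects.
\begin{itemize}
\item The \emph{cell} $x\in\Z^d$ is the cube of side $R$ centered at $Rx$. Distances are measured in cells unless we say otherwise.
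\item Some disjoint pieces of trajectories are declared to be \emph{passages}. A passage begins and ends with a pair of a mirror, and its two end ports lie in the same cell. One end is marked $+$ and the other $-$.
\item The passages with ends in cell $x$ form the \emph{junction} $x$, and $\deg x$ is their number. They define a bijection $\pi_x$ from the $+$ ports to the $-$ ports, which we call the two \emph{sides} of the junction.
\item The pieces of trajectories left after removing all passages are the \emph{links}. A link may be closed or infinite. Its \emph{track} is the set of endpoints of those of its lanes that lie in no passage of a lower level. Along a link, the track moves between equal or adjacent cells.
\item A \emph{state} $(x,s)$ describes a ray entering junction $x$ through side $s$. For $u=(x,s)$ and $v=(y,s')$, let $A(u,v)$ be the number of ports on side $-s$ of $x$ whose link ends on side $s'$ of $y$.
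\end{itemize}
Thus a junction is a deck, $\pi_x$ is its order, and $A(u,\cdot)$ is its composition. Let $L$ be the largest odd integer not exceeding $D^{1/(100d)}$, and put
\[
B=L^d\leq D^{0.01},\qquad r=\ln^4D,\qquad \delta=L^{-6/5}.
\]
We always assume that $D$ is large. The symbol $o(1)$ refers to $D\to\infty$ and is uniform in the level. A probability is \emph{negligible} if it is at most $e^{-c\ln^2D}$.

A link is \emph{short} if its track has diameter at most $rR$ in the original lattice. Each level also has a $\sigma$-field $\F$ and a deterministic stochastic matrix $w$ on the states. Let $\nu_x$ be the law of $\pi_x$ given $\F$. A cell $x$ and its junction are \emph{good} if
\begin{enumerate}
\item[(g1)] $d_{tv}(\nu_x,\mathrm{uniform})\leq D^{-1/2}$;
\item[(g2)] $\|A(u,\cdot)-Dw(u,\cdot)\|\leq\delta D$ for both states $u$ at $x$;
\item[(g3)] every link whose track meets cell $x$ is short.
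\end{enumerate}
Otherwise they are \emph{bad}. A good junction satisfies $|\deg x-D|\leq\delta D$. We ask four properties of a level. The constant $c_0\in(0,1/(2d)]$ will be fixed in Lemma~\ref{lem:kernel}.
\begin{enumerate}
\item[(P1)] The $\sigma$-field $\F$ determines the sides of all junctions, and the ends and tracks of all links. Given $\F$, the $\pi_x$ are independent.
\item[(P2)] The matrix $w$ is invariant under translations, lattice symmetries, and the exchange of the two sides of any one junction. The step law $\mu$ that it induces on $\Z^d$ is supported on $\{|x|\leq r\}$ and has $\mu(e_1)\geq c_0$.
\item[(P3)] The passages of junction $x$ stay within distance $r$ of $x$. This junction, the law $\nu_x$, and the junctions of lower levels inside cell $x$ are functions of the mirrors and labels within distance $r$ of $x$. The law of the whole structure is invariant under the symmetries of the grid of cells.
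\item[(P4)] A given cell is bad with probability at most $B^{-3}$.
\end{enumerate}
To follow a link it is enough to know the junctions of all levels along its track. So by (P3), the mirrors and labels within distance $3r$ of $x$ determine whether $x$ is good and, if so, its counts $A(u,\cdot)$.

\begin{example}\label{ex:zero}
At level $0$, take $R=1$ and $D=dM$. The passages are the pairs of the mirrors, oriented by fair coins, and the links are the lanes. Let $\F$ record the sides, the vertices whose mirror was drawn from $\lambda_1$, and those mirrors. At every other vertex $\nu_x$ is exactly uniform. Let $w$ step to a uniform side of a uniform neighbor. Between two neighboring uniform mirrors, $A(u,v)$ has mean $M/4=Dw(u,v)$ and variance $O(M)$. Hence a cell is bad with probability at most $(2d+1)\varepsilon+C/(\delta^2D)\leq B^{-3}$, and (P1)--(P4) hold.
\end{example}

\begin{proposition}\label{prop:step}
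Given a level satisfying (P1)--(P4) with $D$ large enough, there is a next level satisfying (P1)--(P4), with
\[
R'=LR,\qquad cDL^{d-2}\leq D'\leq D^{1.01}.
\]
Every new passage contains at least two old ones.
\end{proposition}

Primes on the parameters refer to the new level, and we call its cells \emph{boxes}. The bounds on $D'$ give $L^{1.003}\leq L'\leq2L^{1.01}$.

Here is the plan. We arrange the junctions of a box in layers, and select pieces of trajectories that visit the layers in order. We condition on everything except how the selected pieces continue inside each junction. These continuations remain independent and nearly uniform (Lemma~\ref{lem:cond}). If the numbers of pieces between junctions are balanced, their composition is a well-shuffled larger deck (Lemma~\ref{lem:shuffle}). It remains to prove that the counts are concentrated. Errors do not accumulate, because $w'$ is defined as an expectation. Any systematic error is absorbed into $w'$, and isotropy prevents it from creating a drift.

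\subsection{Shuffling a large deck with small ones}
Put $\kappa=L^{-1/25}$ and $h=3000d$.

\begin{lemma}\label{lem:shuffle}
Let $V_1,\dots,V_h$ be disjoint sets of nodes with $100\leq|V_t|\leq B$. Each node has at most $2D$ inputs, and sends them to its outputs by an independent uniform bijection. The outputs of $V_t$ are wired bijectively to the inputs of $V_{t+1}$, with $Q(x,y)$ wires from $x$ to $y$. Suppose that for each $t<h$ there is $m_t\geq D^{0.98}$ such that the average of $|Q(x,y)-m_t|$ over any row or column of $V_t\times V_{t+1}$ is at most $\kappa m_t$. Then the resulting bijection from the inputs of $V_1$ to the outputs of $V_h$ is within $D^{-1/3}$ of uniform in total variation.
\end{lemma}

\begin{proof}
Put a card of color $i$ on each input of node $i\in V_1$. Let $T_t(i,x)$ count the cards of color $i$ entering $x\in V_t$. The tables $T_t$ form a Markov chain. Permuting the inputs of a node of $V_1$, or the outputs of a node of $V_h$, does not change the law of the bijection. Hence the bijection is uniform given $T_h$. Shuffling all cards beforehand would make it exactly uniform. So it suffices to compare $T_h$ with the table $\widetilde T_h$ obtained from an arbitrary initial arrangement of the same cards.

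We first bring the two tables close. At each node, pair up cards of equal color in the two copies as far as possible, and use the same bijection in both. Let $\Delta_t=\|T_t-\widetilde T_t\|$. The next node of a given card has a law within $3\kappa$ of uniform in $\ell^1$, and each row of $T_t-\widetilde T_t$ sums to zero. Thus the conditional mean of $T_{t+1}-\widetilde T_{t+1}$ has norm at most $3\kappa\Delta_t$. Each of its at most $B^2$ entries is a signed sum of independent hypergeometric variables, and their variances add up to at most $\Delta_t$. Therefore
\[
\E\Delta_{t+1}\leq3\kappa\E\Delta_t+B\sqrt{\E\Delta_t}\leq4\kappa\E\Delta_t+B^2/(4\kappa).
\]
Since $\Delta_1\leq4BD$ and $(4\kappa)^{h-2}D\leq1$, we get $\E\Delta_{h-1}\leq D^{0.03}$.

Color $i$ has $n_i\geq D^{0.98}$ cards. Given $T_{h-2}$, the mean of $T_{h-1}(i,\cdot)$ is within $3\kappa n_i$ of the constant vector with the same sum. Its expected distance from this mean is at most $\sqrt{Bn_i}$. By Markov's inequality, outside an event of probability $O(D^{-0.47})$, we have $\Delta_{h-1}\leq D^{1/2}$, and each color has at least $2D^{0.96}$ cards at nine tenths or more of the nodes of $V_{h-1}$. In that case we can pass from $T_{h-1}$ to $\widetilde T_{h-1}$ by at most $\Delta_{h-1}$ exchanges of the colors of two cards. All intermediate tables have the same property with $D^{0.96}$ in place of $2D^{0.96}$.

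Consider one exchange, between colors $i,i'$ at nodes $x,x'$. Condition on the bijections at $x$ and $x'$, which send the two cards to $y$ and $y'$. If $y=y'$, the exchange does not affect $T_h$. Otherwise it adds $\pm\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$ to the rows $i,i'$ and columns $y,y'$. Choose a third node of $V_{h-1}$ with at least $D^{0.96}$ cards of each of the two colors and at least $m_{h-1}/2$ wires to each of $y,y'$. The column hypothesis shows that such a node exists.

This node contributes an independent table to $T_h$. Its four relevant entries are hypergeometric with means at least $D^{0.93}$, so they all exceed $D^{0.9}$ with probability $1-O(D^{-0.9})$. Given its other entries, the margins of these four are fixed, and one of the four is hypergeometric and determines the rest. When all margins exceed $D^{0.9}$, its variance is at least $D^{0.8}/8$. A hypergeometric law is log-concave. Its distance from its unit shift is therefore its largest atom, which is at most a constant divided by its standard deviation. So one exchange changes the law of $T_h$ by $O(D^{-0.4})$. The total distance is $O(D^{-0.37})$.
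\end{proof}

\subsection{Drawing with replacement}
If cards were returned to their decks, the ray would be a Markov chain. We collect the estimates we need for such chains. By (P2), $\mu$ has mean zero and covariance $\sigma^2I$, with $2c_0\leq\sigma^2\leq r^2$. Put
\[
\theta=\sigma^2/L^2,\qquad n=\lceil\theta^{-1}\ln^3D\rceil,\qquad \ell=L\ln^3D.
\]
A stochastic matrix $W$ on the states is \emph{admissible} if its steps have length at most $2r$ and $\|W(u,\cdot)-w(u,\cdot)\|\leq3\delta$ for all $u$. Define
\[
G_W=\sum_{t\geq0}(1-\theta)^tW^t,\qquad K_W=\theta G_WW.
\]
If each state visited by the $W$-walk is marked independently with probability $\theta$, then $K_W$ is the transition matrix between successive marked states.

\begin{lemma}\label{lem:walk}
Let $W$ be admissible.
\begin{enumerate}
\item[(a)] For $x\neq y$ we have $K_w((x,s),(y,s'))=g(y-x)/2$, where $g$ is invariant under lattice symmetries and $g(y)\geq c_1/B$ for $|y|\leq2L$. The constant $c_1\in(0,1)$ does not depend on $c_0$.
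\item[(b)] The rows and columns of $K_W-K_w$ have norm at most $L^{-1/5+o(1)}$. The column sums of $K_W$ and $\theta G_W$ are at most $1+L^{-1/5+o(1)}$.
\item[(c)] If $u,u'$ are within distance $20r$, then $\theta\|G_W(u,\cdot)-G_W(u',\cdot)\|\leq L^{-1+o(1)}$.
\item[(d)] If $u,v$ are at distance $\rho$, then $G_W(u,v)\leq L^{o(1)}\big((1+\rho)^{-1/2}+L^{-1/5}\big)$.
\item[(e)] Consider a process with steps of length at most $2r$, whose conditional step laws are within $4\delta$ of those of $w$ in $\ell^1$. Outside a negligible event, its first $n$ steps have diameter at most $\ell/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_\mu=\sum_t(1-\theta)^t\mu^{*t}$. Exchanging the sides of $y$ shows that $G_w((x,s),(y,s'))=G_\mu(y-x)/2$ for $y\neq x$. The same argument gives the formula in (a), with $g=\theta\mu*G_\mu$. It also shows that $w$ is doubly stochastic.

Let $p_\tau$ be the law at time $\tau$ of the walk that makes $\mu$-steps at rate one. Then $\theta G_\mu=\E p_\tau$, where $\tau$ is exponential with mean $(1-\theta)/\theta$. Suppose that $1\leq\theta\tau\leq2$, which has probability at least $1/5$. For $|\xi|\leq L^{-3/4}$,
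\[
\tau(1-\hat\mu(\xi))=\tfrac12\tau\sigma^2\textstyle\sum_i\xi_i^2+O(\tau r^4L^{-3}),
\]
and the error is $o(1)$. On the rest of $[-\pi,\pi]^d$, the left side is at least $L^{1/2-o(1)}$, because $\mu(\pm e_i)\geq c_0$. Fourier inversion shows that $p_\tau$ is uniformly within $o(L^{-d})$ of the Gaussian density with variance $\tau\sigma^2\in[L^2,2L^2]$ in each coordinate. This proves (a).

The law $\mu$ is a mixture that gives weight $2dc_0$ to a step of simple random walk. The usual estimates for that walk therefore give
\[
\max_y\mu^{*t}(y)\leq C(1+t)^{-3/2},\qquad \|p_\tau-p_\tau(\cdot-x)\|\leq C|x|\tau^{-1/2}.
\]
Only times $t\geq|y|/r$ contribute to $G_\mu(y)$. So $G_\mu\leq C$, and (d) holds for $w$. Averaging the second bound over $\tau$ gives (c) for $w$.

Now put $E=(1-\theta)(W-w)G_w$. The rows of $W-w$ sum to zero, so
\[
|E(u,v)|\leq3\delta\sum_{u'}|G_w(u',v)-G_w(u,v)|,
\]
where $u'$ ranges over the states within distance $2r$ of $u$. By (c) for $w$ and translation invariance, all rows and columns of $E$ have norm at most $\delta L^{1+o(1)}=L^{-1/5+o(1)}$. The same is then true of $\bar E=\sum_{m\geq1}E^m$. Parts (b), (c) and (d) follow from
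\[
G_W=G_w+G_w\bar E,\qquad K_W-K_w=\theta G_w(W-w)+\theta G_w\bar EW.
\]

In (e), each coordinate has total drift at most $Cn\delta r=L^{4/5+o(1)}$ and total conditional variance at most $3L^2\ln^3D$. Freedman's inequality completes the proof.
\end{proof}

\subsection{The next level and its conditional law}
Let $k=3h$. Give each junction an independent uniform \emph{layer} in $\{1,\dots,k\}$ and an independent uniform \emph{entry side}. Give each port two independent uniform labels $U,U'\in[0,1]$.

A passage is \emph{marked} if its junction is good and its $+$ port has $U\leq\theta$. A \emph{leg} is the piece of a trajectory between two consecutive marked passages. A leg between distinct junctions $x,y$ of one box is \emph{accepted} if the labels $U'$ at its two ends add up, modulo one, to at most $c_1/(Bg(y-x))$. It is \emph{tame} if the tracks of its links stay within distance $3\ell$ of the center of that box. A junction is \emph{eligible} if all cells within distance $L^{1/10}$ of it are good.

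A \emph{chain} of a box consists of $k$ consecutive marked passages of a trajectory, together with the legs between them, subject to two conditions. The $t$-th passage belongs to an eligible junction of layer $t$ in the box, and is entered through the entry side. All $k-1$ legs are accepted and tame. A ray may traverse a chain in either direction.

A marked passage determines the chain that contains it, so distinct chains are disjoint. The chains are the new passages, with the end in layer $1$ on the $+$ side. Call a marked passage \emph{hidden} if it belongs to a chain. Let $\F'$ be generated by $\F$, the new labels, and the pairs of end ports of all old passages that are not hidden. These \emph{revealed pairs} are all that we learn about those passages; their interiors are not revealed.

\begin{lemma}\label{lem:cond}
Given $\F'$, the $\pi_x$ are independent, and $\pi_x$ has the law $\nu_x$ conditioned on its revealed pairs. The new level satisfies (P1) and (P3).
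\end{lemma}

\begin{proof}
At one junction, match the hidden $+$ ports to the hidden $-$ ports in a different way. The resulting passages are still marked, and no leg changes. Each hidden entry port is still preceded by the initial part of a chain, and each hidden exit port is still followed by the final part of one. So all hidden ports remain hidden. An accepted leg of a chain, old or new, has an originally hidden port at both ends or at neither. Hence a new chain that uses a port which was not hidden uses no hidden port at all, and would have been a chain before. Thus the set of hidden ports does not change.

Now fix $\F$, the labels, and the $\pi_x$ outside a finite set $S$. By the previous paragraph, the configurations on $S$ with a prescribed collection of revealed pairs are exactly those that contain these pairs. This is a product event, and the first assertion follows from (P1).

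The $\sigma$-field $\F'$ determines the new ports and links, and all legs. The new bijection of a box is then a function of the hidden pairs in that box, which gives (P1). The chains of a box and the conditional law of its bijection are determined by the junctions, labels and goodness of the cells within distance $4\ell$ of its center. Since $4\ell+3r\leq rL/2$, and all rules respect the symmetries of the grid of boxes, (P3) follows.
\end{proof}

We define $D'$ and $w'$ by computing the new counts as if the cards were drawn with replacement. Fix a box $z$, and let $\Nb$ be the set of cells within distance $10rL$ of its center. For a state $u$ at junction $x$, set
\[
(W(u,\cdot),\,D_x)=
\begin{cases}
(A(u,\cdot)/\deg x,\ \deg x)&\text{if $x\in\Nb$ is good},\\
(w(u,\cdot),\ D)&\text{otherwise}.
\end{cases}
\]
This $W$ is admissible. Let $N=k(1+\lceil\ln^2D\rceil)$. An \emph{itinerary} is a sequence $u_0,\dots,u_N$ of successive marked states, with an independent uniform acceptance variable for each leg. Outside a negligible event it takes at most $n$ steps of the walk. An \emph{ideal chain} is a run of $k$ consecutive states of the itinerary that satisfies the rules for a chain, in either direction, in a box within $r$ boxes of $z$. Eligibility and tameness are ignored here.

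For each junction $x$ of layer $1$ in $z$, start an itinerary of the $W$-walk at the entry side of $x$, and give it weight $\theta D_x$. Let $F((z,+),v)$ be the total weighted probability that $u_0,\dots,u_{k-1}$ is an ideal chain and that the next ideal chain is entered at the new state $v$. Define $F((z,-),v)$ in the same way, starting from layer $k$ in the opposite direction. Finally, set
\[
D'=\sum_v\E F(u,v),\qquad w'(u,v)=\E F(u,v)/D'.
\]

We record two facts about itineraries. First, acceptance makes the kernel flat: under $K_w$, a leg reaches a given side of another junction of the same box and is accepted with probability exactly $c_1/(2B)$. Suppose that we designate at least $B/(2k)$ junctions of each layer, either in the current box or in an adjacent one. By Lemma~\ref{lem:walk}(a),(b),
\begin{equation}\label{eq:success}
\PP(\text{the next $k$ marked states obey the chain rules on these junctions})\geq c_2,
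\end{equation}
where $c_2=(c_1/(5k))^k$ and tameness is ignored.

Second, let $(X_t)$ be a marked walk that uses another matrix $W_1$, with steps of length at most $10r$, before a stopping time $T$, and uses $W$ afterwards. The total variation distance between its itinerary and that of the $W$-walk is at most
\begin{equation}\label{eq:replace}
L^{-1+o(1)}\,\E\sum_{t<T}\|W_1(X_t,\cdot)-W(X_t,\cdot)\|.
\end{equation}
To see this, replace the steps one at a time. If the walk arrives at $u$, with the mark there still undecided, and continues with $W$, its next marked state has law $\theta G_W(u,\cdot)$. Lemma~\ref{lem:walk}(c) then bounds the effect of each replacement.

\begin{lemma}\label{lem:kernel}
With $c_0=c_2^2/(16k)$, the matrix $w'$ satisfies (P2), and $c\theta DB\leq D'\leq2\theta DB$. Outside a negligible event, both new states $u$ at $z$ satisfy
\[
\|F(u,\cdot)-D'w'(u,\cdot)\|\leq L^{-7/5+o(1)}D'.
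\]
\end{lemma}

\begin{proof}
Reversing the order of the layers and all entry sides in one box preserves the law of the labels. It exchanges the two sides of that box in the definition of $F$. The other symmetries of $w'$ follow from (P3), and its range is at most $r$. The total weight is at most $2\theta DB$. With probability at least $1/2$, both $z$ and $z+e_1$ have at least $B/(2k)$ junctions in each layer. Applying \eqref{eq:success} twice, the expected weight that goes to $z+e_1$ is at least $c_2^2\theta DB/(8k)$. This proves the first assertion.

The variable $F(u,v)$ is a function of $BL^{o(1)}$ independent blocks, namely the mirrors and labels of each cell within distance $11rL$ of the center of $z$. We bound the effect of changing one block. By Lemma~\ref{lem:walk}(b), for any admissible matrix and any $i\leq N$,
\begin{equation}\label{eq:mass}
\text{the weight of the itineraries with $u_i$ at a given state is at most }4\theta D.
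\end{equation}
By the bound on the columns of $G_W$, the weighted number of visits of the walk to a given state is then at most $8ND$.

Changing one block changes $L^{o(1)}$ rows of $W$, each by at most $6\delta$. By \eqref{eq:replace}, this changes $F(u,v)$ by at most $\delta DL^{-1+o(1)}\leq\theta D$. It changes $L^{o(1)}$ initial weights, each by at most $2\theta\delta D$. It also changes the layer and entry side of one junction, which has an effect of at most $CN\theta D$ by \eqref{eq:mass}. The total effect is at most $\theta DL^{o(1)}$.

McDiarmid's inequality now gives $|F(u,v)-\E F(u,v)|\leq\theta DL^{d/2+1/10}$ outside a negligible event. There are $L^{o(1)}$ relevant states $v$, and $d/2-1/10\geq7/5$.
\end{proof}

\subsection{Removing the conditioning}
We now return to the actual rays and show that the box $z$ is likely to be good. Let $Z$ be the set of bad cells in $\Nb$. Let $\mathcal E$ be the event that $Z$ has diameter at most $6r$, and that each box within $9r$ boxes of $z$ has at least $B/(2k)$ eligible junctions in each layer. Two cells at distance more than $6r$ are bad independently. A set $Z$ of diameter at most $6r$ makes only $O(L^{d/10})$ junctions ineligible. Hence
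\begin{equation}\label{eq:E}
\PP(\mathcal E^c)\leq(|\Nb|B^{-3})^2+e^{-cB}=B^{-4+o(1)}.
\end{equation}

Fix $\F$, the layers and the entry sides, so that $\mathcal E$ holds. Fix also $\pi_x$ for $x\notin\Nb\setminus Z$. Let $\PP^*$ be the law under which the remaining $\pi_x$ are independent and exactly uniform. By (g1), passing to $\PP^*$ changes probabilities by at most $|\Nb|D^{-1/2}\leq D^{-0.48}$.

An old link whose track comes within $6rL$ of the center either meets a good cell or has its track inside $Z$. In both cases its track has diameter at most $7r$ cells.

\begin{lemma}\label{lem:short}
The following holds outside a $\PP^*$-negligible event. Start a ray at any port of a junction within $5rL$ of the center of $z$ and at distance at least $2\ell$ from $Z$. Within $n$ passages it closes up or runs through a whole chain, and until then it stays within distance $\ell$ of its start. Consequently, $z$ satisfies (g3).
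\end{lemma}

\begin{proof}
Expose the passages as the ray meets them. Suppose that it has made fewer than $n$ of them, has not closed up, and is within distance $\ell$ of its start. Its exit port is then uniform among the unused ports on the opposite side. So its next state has a conditional law within $Cn/D$ of the appropriate row of $W$. Its mark and acceptance variables are fresh. As soon as one of the three conditions fails, continue the process as a $W$-walk.

Outside a negligible event, the first $n$ steps have diameter at most $\ell/3$, by Lemma~\ref{lem:walk}(e), and contain $\lceil\ln^2D\rceil$ successive groups of $k$ marked states. While the process is within distance $\ell$ of its start, \eqref{eq:success} applies to the eligible junctions. Each group therefore obeys the chain rules with conditional probability at least $c_2-Cn^2/D$. It is negligible that all groups fail, and the bound on the diameter makes all legs tame. A union bound over at most $4D|\Nb|$ ports proves the first assertion.

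Suppose that the track of a new link meets $z$ and has diameter more than $rR'$ in the original lattice. Then it reaches distance $rL/3$ from the center. On the way it passes junctions at distances $rL/10+O(r)$ and $rL/5+O(r)$, and one of them is at least $2\ell$ away from $Z$. From there the link travels farther than $\ell$ without closing up or meeting a chain, a contradiction. Since $r\leq r'$, this gives (g3).
\end{proof}

Next we compare counts of rays with probabilities for a walk. A ray that enters a bad junction near $z$ moves deterministically until it reaches a good one. For a state $u$ at a good junction, let $\widehat W(u,\cdot)$ be the law of the next good state of a ray that leaves through a uniform exit port. Its steps have length at most $10r$. It agrees with $W$ outside the set $Z^+$ of junctions within distance $2r$ of $Z$. Distinct exit ports lead to distinct entry ports, so
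\begin{equation}\label{eq:stationary}
\sum_u\deg(u)\widehat W(u,v)\leq\deg(v),
\end{equation}
where the degree of a state is that of its junction.

Let $x$ be a good junction in $z$, and choose one of its passages uniformly. Explore its trajectory in both directions, stopping after $n$ passages at good junctions or on moving farther than $\ell$ from $x$. Record the states, marks and acceptance variables. The \emph{model exploration} is the same record for two independent marked $\widehat W$-walks started at the two states of $x$, with a common initial mark. Between visits to $Z^+$ these are $W$-walks. So by Lemma~\ref{lem:walk}(e), it is negligible that they are stopped before completing $N$ legs.

The two explorations can be coupled to agree until a sampled exit port, or the port it leads to, has been seen before. This has probability $O(n^2/D)$. The same holds jointly for two independently chosen passages. Consequently, for any property of the record, the number $Y$ of passages of $x$ having it has variance $O(n^2D)$. If $p$ is the probability of the property in the model exploration, Chebyshev's inequality gives
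\begin{equation}\label{eq:count}
\PP^*\big(|Y-p\deg x|>D^{3/4}\big)\leq D^{-0.48}.
\end{equation}

\begin{lemma}\label{lem:counts}
With $\PP^*$-probability at least $1-D^{-0.4}$, both new states $u$ at $z$ satisfy
\[
\|A'(u,\cdot)-F(u,\cdot)\|\leq L^{-2+o(1)}D'.
\]
\end{lemma}

\begin{proof}
We treat $u=(z,+)$; the other state is symmetric. Follow each marked passage at a junction of layer $1$ in $z$ forward for $N$ legs. Call it \emph{undecided} in any of three cases: the exploration stops early; a marked state is at an ineligible junction; or the itinerary begins with an ideal chain and contains no second one. For any other passage, the ideal chains of the itinerary are exactly its actual chains. Thus, up to the number of undecided passages, $A'(u,\cdot)$ counts the events that define $F(u,\cdot)$. By \eqref{eq:count}, we can replace all these counts, including the number of undecided passages, by their model values. The total error is $BD^{3/4}L^{o(1)}$.

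The model values give weight $\theta\deg x$ to the walk started at $x$. By \eqref{eq:stationary}, the weighted number of visits to $Z^+$ in $n$ steps is at most $C\theta nD|Z^+|=DL^{o(1)}$. So by \eqref{eq:replace}, replacing $\widehat W$ by $W$ costs at most $DL^{-1+o(1)}$.

For the $W$-walk, \eqref{eq:mass} bounds the weight of the itineraries with a marked state at an ineligible junction by $\theta DL^{d/10+o(1)}$. This includes those started at bad junctions. The other two reasons for being undecided have negligible probability, by Lemma~\ref{lem:walk}(e) and \eqref{eq:success}. Dividing all errors by $D'\geq c\theta DL^d$ gives at most $L^{1-d+o(1)}$.
\end{proof}

\begin{lemma}\label{lem:uniform}
Under the original law, the probability that $\mathcal E$ holds and $z$ violates (g1) is at most $D^{-1/5}$.
\end{lemma}

\begin{proof}
Let $V_t$ be the set of eligible junctions of layer $t$ in $z$. For $x\in V_t$ and $y\in V_{t+1}$, let $Q(x,y)$ be the number of chains whose marked passages include one at $x$ and one at $y$. Put
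\[
m_t=\theta D\Big(\frac{c_1}{2B}\Big)^{k-1}\prod_{s\neq t,t+1}|V_s|\ \geq\ \frac{c\theta D}{B}\ \geq\ D^{0.98}.
\]
In the model exploration from a marked passage at $x$, follow $k-t$ legs forward and $t-1$ legs backward, and stop as soon as a chain rule fails. Each of these legs starts at an eligible junction. By Lemma~\ref{lem:walk}(d), it meets $Z^+$ with probability at most $L^{-1/20+o(1)}$. By Lemma~\ref{lem:walk}(b), the law of the marked states is therefore within $L^{-1/20+o(1)}$ of the law given by $K_w$.

Under $K_w$, the probability of obtaining a chain through a given $y\in V_{t+1}$ is exactly $m_t/(\theta D)$. Hence \eqref{eq:count} gives
\[
\sum_{y\in V_{t+1}}|Q(x,y)-m_t|\leq\theta DL^{-1/20+o(1)}+CBD^{3/4}\leq\kappa m_t|V_{t+1}|.
\]
The columns are treated in the same way. All these bounds hold together with $\PP^*$-probability at least $1-D^{-0.4}$. They are the hypotheses of Lemma~\ref{lem:shuffle} for each of the three consecutive blocks of $h$ layers.

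We return to the original law. For two laws $\nu,\lambda$ on a finite set, with $\lambda$ positive, and a partition $\mathcal P$, the triangle inequality gives
\[
\E_\nu\, d_{tv}\big(\nu(\cdot\mid\mathcal P),\lambda(\cdot\mid\mathcal P)\big)\leq2d_{tv}(\nu,\lambda).
\]
Apply this to the bijections at the eligible junctions of $z$, with $\lambda$ uniform and $\mathcal P$ given by the revealed pairs. By Lemma~\ref{lem:cond}, (g1) and Markov's inequality, the conditional joint law of the hidden pairs is within $D^{-1/4}$ of uniform, except with probability $2BD^{-1/4}$.

When both estimates hold, the three blocks define conditionally independent bijections, each within $2D^{-1/4}$ of uniform. The $\ell^1$ distance from the uniform law is submultiplicative under independent composition. So the new bijection is within $32D^{-3/4}\leq(D')^{-1/2}$ of uniform.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
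Lemmas~\ref{lem:cond} and~\ref{lem:kernel} give (P1)--(P3) and the bounds on $D'$. Lemmas~\ref{lem:uniform} and~\ref{lem:short} give (g1) and (g3). Lemmas~\ref{lem:kernel} and~\ref{lem:counts} give (g2), since $\delta'\geq L^{-1.22}$. Together with \eqref{eq:E} and the cost of passing to $\PP^*$, they show that $z$ is bad with probability at most
\[
B^{-4+o(1)}+CD^{-1/5}\leq(B')^{-3}.
\]
This is (P4).
\end{proof}

It remains to show that few trajectories are lost from one level to the next. Call a port of a junction \emph{lost} if its trajectory contains no passage of the next level.

\begin{lemma}\label{lem:lost}
Let $x$ be a cell in the box $z$. With probability at least $1-L^{-1/3}$, the following statements hold.
\begin{enumerate}
\item[(a)] All cells within distance $3r$ of $x$ are good, and together they have at most $L^{1/2}$ lost ports.
\item[(b)] Every new passage or link with an end within $3r'$ boxes of $z$ meets at most $L^{2+o(1)}$ old cells.
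\end{enumerate}
At level $0$, a given port is lost with probability at most $L^{-1/3}$.
\end{lemma}

\begin{proof}
With probability $1-B^{-2+o(1)}$, the event $\mathcal E$ holds and $Z$ is empty. Work under $\PP^*$. On the event of Lemma~\ref{lem:short}, each piece in (b) consists of at most $n$ old passages and $n+1$ short links. Each of these meets $L^{o(1)}$ cells, which proves (b).

On the same event, a ray that enters a lost port closes up within $n$ passages. To do so it must leave one particular junction through one particular port, namely the other end of the link at its starting port. This has conditional probability at most $2/D$ at each visit to that junction. For the $W$-walk, the expected number of such visits in $n$ steps is at most $C(1+n\theta)\max G_W=L^{o(1)}$, by Lemma~\ref{lem:walk}(d). For the ray it is larger by at most $Cn^3/D$. So each port is lost with $\PP^*$-probability at most $L^{o(1)}/D$. This gives the last assertion. There are $DL^{o(1)}$ ports in (a), and Markov's inequality completes the proof.
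\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For $M$ large, Example~\ref{ex:zero} and Proposition~\ref{prop:step} produce levels $j=0,1,\dots$ with $L_{j+1}\geq L_j^{1.003}$. Let $Y_j$ be the set of ports of the original lattice whose trajectory contains a passage of level $j$ but none of level $j+1$. A given port lies in $Y_0$ with probability at most $L_0^{-1/3}$.

Fix a cell $z$ of level $j+1$. Apply Lemma~\ref{lem:lost}(a) at level $j+1$ to this cell, and Lemma~\ref{lem:lost}(b) at level $j$ to the same cell regarded as a box. Both conclusions hold with probability at least $1-2L_j^{-1/3}$.

A port of $Y_{j+1}$ inside $z$ lies on a passage or a link of level $j+1$. In the second case the track of the link meets $z$ or an adjacent cell, so the link is short. It has an end, because its trajectory contains a passage. In either case the piece ends at a lost port within distance $3r_{j+1}$ of $z$. There are at most $2L_{j+1}^{1/2}$ such pieces, and each meets at most $L_j^{2+o(1)}$ of the $L_j^d$ cells of level $j$ in $z$. The expected fraction of the ports in $z$ that lie in $Y_{j+1}$ is therefore at most
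\[
2L_j^{-1/3}+L_j^{2.51-d+o(1)}\leq3L_j^{-1/3}.
\]

A passage of level $J$ contains at least $2^J$ pairs of mirrors. So the ports of a closed trajectory of length less than $2^J$ lie in $Y_0\cup\dots\cup Y_{J-1}$. By isotropy and translation invariance, all ports have the same probability of lying on such a trajectory. Averaging over a cell of level $J$ and letting $J\to\infty$, we obtain
\[
\PP(\text{a given lane lies on a closed trajectory})\leq4\sum_{j\geq0}L_j^{-1/3}\leq CM^{-1/(300d)}.
\]
This is at most $M^{-1/(400d)}$ when $M$ is large.
\end{proof}

\section{Discussion}
The assumption $d\geq3$ is used several times, and most visibly in the growth $D'\geq cDL^{d-2}$ of the decks. This is the growth of the electrical conductance of a cube. In the plane there is no such gain, in agreement with the expectation that all trajectories are closed. We have not tried to optimize $M_0(d)$, and the value given by the proof is very large.

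Proposition~\ref{prop:step} uses the mirrors only through (P1)--(P4). To treat a single lane with sparse mirrors, it would therefore be enough to construct one level with these properties and with $D$ large. The main obstacle we see is (g1). Lemma~\ref{lem:shuffle} needs many wires between the nodes of consecutive layers, whereas sparse mirrors form a network of bounded degree. We do not know how to carry out this first step.

Finally, the proof shows that rays escape but does not identify their scaling limit. We expect an infinite ray to converge to Brownian motion. A proof along these lines would have to follow the lengths of passages and links from one level to the next, in addition to their numbers.

\end{document}
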